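\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title[Generic regularity for the Stefan problem in every dimension]{Generic regularity in time for the Stefan problem\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for every $n$, the set of singular times of a solution of the Stefan problem in $\R^{n+1}$ has Hausdorff dimension $0$. In particular the free boundary is smooth at almost every time, which was known only for $n\le4$. The main step is a Sard-type estimate at points of the lower strata: for every $k$, the singular times in a ball of small radius $d$ are covered by a bounded number of intervals of length $d^k$.
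\end{abstract}
\maketitle

\section{Introduction}
The one-phase Stefan problem is the classical model for melting ice. Following Duvaut \cite{Duv}, we work with the time integral $u$ of the temperature, which locally solves
\begin{equation}\label{eq:SP}
\begin{cases}
(\Delta-\partial_t)u=\chi_{\{u>0\}},\\
u\ge0,\quad \partial_tu\ge0,\\
\partial_tu>0\quad\text{in }\{u>0\},
\end{cases}
\qquad\text{in }\Omega\times(0,T)\subset\R^n\times\R .
\end{equation}
By the work of Caffarelli \cite{Caf77} and Kinderlehrer--Nirenberg \cite{KN}, the free boundary $\partial\{u>0\}$ is $C^\infty$ away from a closed set $\Sigma$ of singular points. At each $X_0\in\Sigma$ one has \cite{Bla,LM}
\begin{equation}\label{eq:blowup}
u(X_0+(x,t))=p_{X_0}(x)+o(|x|^2+|t|),
\end{equation}
where $p_{X_0}\ge0$ is a homogeneous quadratic polynomial with $\Delta p_{X_0}=1$. This splits $\Sigma$ into the strata $\Sigma_j=\{X_0:\dim\{p_{X_0}=0\}=j\}$, $0\le j\le n-1$.

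We are interested in the size of the set of singular times
\[
\cS=\{t\in(0,T):(x,t)\in\Sigma\text{ for some }x\in\Omega\}.
\]
Figalli, Ros-Oton and Serra \cite{FRS} proved that $\dim_{\mathcal H}\cS=0$ if $n=2$ and $\dim_{\mathcal H}\cS\le\frac12$ if $n=3$. They left open whether the bound $\frac12$ is sharp, and suggested that it might be. Colombo \cite{Col} then proved that $\mathcal H^1(\cS)=0$ if $n=4$. For $n\ge5$, to our knowledge, it was not known whether a solution can be singular at every time. The related elliptic question, Schaeffer's conjecture, has been settled up to dimension four in \cite{FRSell} and in dimension five in \cite{Kim}.

We determine the dimension of $\cS$ for all $n$.

\begin{teo}\label{teo:main}
Let $n\ge1$, let $\Omega\subset\R^n$ be open, and let $u$ be a bounded solution of \eqref{eq:SP}. Then
\[
\dim_{\mathcal H}\cS=0,
\]
and the packing dimension of $\cS$ is $0$ as well. In particular, for almost every $t\in(0,T)$ the free boundary at time $t$ is an $(n-1)$-dimensional manifold of class $C^\infty$.
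\end{teo}

The smooth expansion of \cite{FRS,Col} is enough to treat the maximal stratum $\Sigma_{n-1}$. The difficulty lies in the lower strata, where no such expansion exists. There we prove the following estimate, in which $\BB_d(X_0)$ is the closed Euclidean ball of $\R^{n+1}$ and $\pi_t(x,t)=t$.

\begin{teo}\label{teo:lower}
For all $n\ge2$ and $k\ge1$ there is $N=N(n,k)$ with the following property. If $u$ is a bounded solution of \eqref{eq:SP} and $X_0\in\Sigma\setminus\Sigma_{n-1}$, then for all sufficiently small $d>0$ the set $\pi_t(\Sigma\cap\BB_d(X_0))$ is covered by $N$ intervals of length $d^k$.
\end{teo}

\begin{oss}
Since $\cS$ contains no interval, each connected component of $\Sigma$ lies in one time slice. For $C^1$ curves in $\Sigma$ this goes back to \cite{Caf78}. We do not decide whether $\cS$ must be countable, or whether singular times are finite in number in each compact subset of $\Omega\times(0,T)$.
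\end{oss}

\subsection{Ideas of the proof}
The results of \cite{FRS,Col} compare the dimension of a part of $\Sigma$ with the rate at which the ice disappears near it. In the lower strata this rate is quadratic, because the error in \eqref{eq:blowup} is never of order higher than two \cite{FRS}; see \cite{KW} for radial solutions. This limits the method to $n\le4$. We do not try to improve \eqref{eq:blowup}. Instead, taking $X_0=0$, we study the differences
\[
v_h=u(h+\cdot)-u,\qquad h\in\R^{n+1},
\]
as functions of the parameter $h$. There are three ingredients.

First, near a point of the lower strata the ice concentrates on a set of zero capacity, a fact already exploited in \cite{FRS}. So blow-ups of $v_h$ are caloric, and no frequency lies between $1$ and $2$. This gives a growth dichotomy of three-annulus type, in the spirit of \cite{Sim}; related estimates for the distance between two mean curvature flows appear in \cite{SWX}. It shows that if $h$ is singular then $|v_h|\lesssim|h|r^{2-\eps}$ at scale $r$, even when $r$ is a very high power of $|h|$. It also shows that, in a wide backward paraboloid with vertex at the origin, the free boundary at time $-r^2$ is smooth at scale $r^{1+\eps}$.

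Second, consider the parameters $h$ for which $v_h$ is small down to a given scale. The function $v_h$ is caloric in the water, and near the free boundary its value is quadratically small in terms of its derivatives. Iterating the maximum principle, we find that on this set of parameters $h\mapsto v_h(X)$ is a polynomial of bounded degree, up to an error of any prescribed order.

Third, going down a bounded number of scales, we trap $\Sigma\cap\BB_d$ in a semialgebraic set of bounded complexity, all of whose points look singular down to a high power of $d$. Time is almost constant along curves in such a set. This last step follows the idea of Yomdin's quantitative Sard theorem \cite{Yom}.

\subsection{Structure of the paper}
Section~\ref{sec:notation} contains notation and classical facts. The differences $v_h$ are estimated in Section~\ref{sec:translates} and approximated by polynomials in Section~\ref{sec:poly}. Theorem~\ref{teo:lower} is proved in Section~\ref{sec:lower}. In Section~\ref{sec:main} we treat $\Sigma_{n-1}$ and prove Theorem~\ref{teo:main}; this is the only place where results of \cite{FRS,Col} on the fine structure of $\Sigma$ are used.

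\section{Notation and preliminaries}\label{sec:notation}
For $X=(x,t)$ we denote by $|X|$ the Euclidean norm, and we set
\[
|X|_p=|x|+|t|^{1/2},\qquad \lambda\circ X=(\lambda x,\lambda^2t),\qquad C_\lambda=\overline B_\lambda\times[-\lambda^2,0],\qquad \|w\|_\lambda=\sup_{C_\lambda}|w|.
\]
The symbol $\nabla$ always denotes the gradient in space. A number is \emph{dyadic} if it equals $2^{-j}$ for an integer $j\ge0$.

A solution of \eqref{eq:SP} is of class $C^1$ and $\nabla^2u$ is locally bounded \cite{Caf77,CF}. In particular $\nabla u$ and the temperature $\theta=\partial_tu$ are continuous and vanish on $\{u=0\}$. Since $\Delta u\ge1$ in $\{u>0\}$, we have the nondegeneracy estimate
\begin{equation}\label{eq:nondeg}
\sup_{B_r(x)}u(\cdot,t)\ge\frac{r^2}{2n}\qquad\text{if }(x,t)\in\overline{\{u>0\}}\text{ and }B_r(x)\Subset\Omega.
\end{equation}

We need the classical regularity theory for flat free boundaries, with its uniform estimates. See \cite{Caf77,KN} and \cite[\S\S13--15]{CPS}, and also \cite{Kuk} for the higher regularity.

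\begin{lem}\label{lem:flat}
There are $\delta_0>0$ and $M_2,M_3,\dots$, depending only on $n$, such that the following holds. Let $U$ solve \eqref{eq:SP} in $C_1$, with $|U-\frac12(x\cdot e)_+^2|\le\delta_0$ in $C_1$ for a unit vector $e$. Then the free boundary in $C_{1/2}$ is a smooth graph in the direction $e$ and consists of regular points. Moreover there is $s_0\in(-\frac14,\frac14)$ such that $f(s)=U(se,0)$ vanishes on $[-\frac12,s_0]$, is smooth on $[s_0,\frac12]$, and satisfies there
\[
\tfrac12\le f''\le2,\qquad |f^{(i)}|\le M_i\quad(i\ge2).
\]
\end{lem}
The two-sided bound on $f''$ follows from the bound on $f'''$ by interpolation, after reducing $\delta_0$.

\begin{lem}[\cite{Caf98}]\label{lem:global}
Let $U\ge0$ solve $\Delta U=\chi_{\{U>0\}}$ in $\R^n$, with $\nabla^2U$ bounded and $0\in\partial\{U>0\}$. Then either $U$ is a homogeneous quadratic polynomial, or $\mu^{-2}U(\mu x)\to\frac12(x\cdot e)_+^2$ locally uniformly as $\mu\to0$, for some unit vector $e$.
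\end{lem}
Indeed such a $U$ is convex, so $\{U=0\}$ either has measure zero or has positive density at the origin.

We say that $Z\subset\R^{n+1}$ has \emph{complexity at most $D$} if it is defined by at most $D$ inequalities $P\ge0$, with $P$ a polynomial of degree at most $D$. The next lemma is a variant of the semialgebraic Sard lemma of \cite{Yom}.

\begin{lem}\label{lem:sard}
Let $Z$ have complexity at most $D$ and lie in a ball of radius $1$. Let $F$ be $C^1$ near $Z$, with
\[
|F|\le\tau,\qquad|\nabla F|\le\tau,\qquad\partial_tF\ge\kappa>0\qquad\text{on }Z.
\]
Then $\pi_t(Z)$ is covered by $N(n,D)$ intervals of length $(2n+2)\tau/\kappa$.
\end{lem}
\begin{proof}
The sets of complexity at most $D$ form one semialgebraic family, parametrized by the coefficients. We apply to it definable choice and the $C^1$ monotonicity theorem with parameters \cite[Chapters 3, 6, 7]{vdD}. They give a map $\gamma\colon\pi_t(Z)\to\R^n$ with $(\gamma(t),t)\in Z$, and a partition of $\pi_t(Z)$ into at most $N(n,D)$ points and open intervals, such that on each interval the components of $\gamma$ are $C^1$ and monotone. If $t_1<t_2$ lie in one of these intervals, then $\int_{t_1}^{t_2}|\gamma'|\le2n$. Integrating the derivative of $F(\gamma(t),t)$ we get $\kappa(t_2-t_1)\le2\tau+2n\tau$.
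\end{proof}

\section{Translates of the solution near the lower strata}\label{sec:translates}
In Sections~\ref{sec:translates}--\ref{sec:lower} we fix a point of $\Sigma\setminus\Sigma_{n-1}$. After a translation and a parabolic rescaling it is the origin, and $u$ is defined near $\overline B_3\times[-9,9]$, where $|\nabla u|+|\partial_tu|+|\nabla^2u|\le M$. Since $u\ge0$,
\begin{equation}\label{eq:grad}
|\nabla u|^2\le2Mu\qquad\text{in }\overline B_2\times[-4,4].
\end{equation}
Let $p$ be the blow-up at the origin. We fix a subspace $V\subset\R^n$ of dimension $n-2$ and $c_p>0$ with
\[
p(x)\ge c_p\dist(x,V)^2 .
\]
We also fix points $Y_l=(y_l,-1)$, $0\le l\le n$, with $y_0,\dots,y_n\in B_1\setminus V$ affinely independent.

For $|h|\le1$ let $v_h=u(h+\cdot)-u$, so that $\|v_h\|_1\le M|h|$. Given $\delta>0$, the \emph{separation scale} of $h$ is
\[
\rho(h)=\max\{\lambda\text{ dyadic}:\|v_h\|_\lambda>\delta\lambda^2\},
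\]
with $\rho(h)=0$ if there is no such $\lambda$. Note that $\rho(h)^2\le M|h|/\delta$. The aim of this section is the following result.

\begin{prop}\label{prop:translates}
For every $\eps\in(0,\frac1{10}]$ there are $\delta,\lambda_0,c_0,C>0$ such that the following hold for $|h|\le c_0$, with $\rho=\rho(h)\le\lambda_0\le\frac12$.
\begin{enumerate}[label=(\alph*)]
\item For all dyadic $\lambda\in[\rho,1]$,
\[
\|v_h\|_\lambda\le C|h|\lambda^{2-\eps}+C\rho^{1-\eps}\lambda^{1+\eps}.
\]
\item For all dyadic $\lambda'\in[\rho,\lambda_0]$ and $\lambda\in[\lambda',1]$,
\[
\|v_h\|_\lambda\le C|h|\lambda^{2-\eps}+C(\lambda/\lambda')^{1+\eps}\max_l|v_h(\lambda'\circ Y_l)|.
\]
\item Assume $0\ne h\in\overline{\{u>0\}}$, $\rho\ge|h|^{1/(2\eps)}$ and $u(h)\le c_0\rho^2$. Then there are $\mu\in[c_0\rho,\rho]$ and a unit vector $e$ such that
\[
\|u(h+\cdot)-\tfrac12(x\cdot e)_+^2\|_\mu\le\tfrac12\delta_0\mu^2 .
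\]
In particular, $\rho(h)\le|h|^{1/(2\eps)}$ whenever $h\in\Sigma$.
\item If $h=(\xi,\sigma)$ with $\sigma<0$, then
\[
|\sigma|\le C|h|_p^{3-3\eps}+C\rho^{1-\eps}|h|_p^{1-\eps}.
\]
\end{enumerate}
\end{prop}

\subsection{A growth dichotomy}
\begin{defn}
A function $w\in C(C_1)$ is \emph{admissible} if $|w|$ is subcaloric. It is \emph{$\eta$-thin at scale $\lambda$} if $\lambda\le\eta$ and $w$ is caloric in $C_{\lambda/\eta}\cap\{\dist(x,V)>\eta\lambda\}$. A dyadic $\lambda$ is a \emph{$\beta$-peak} of $w$ if $\|w\|_\lambda>0$ and
\[
\|w\|_\mu\le(\mu/\lambda)^\beta\|w\|_\lambda\qquad\text{for all dyadic }\mu\in[\lambda,1].
\]
\end{defn}
The function $v_h$ is admissible by Kato's inequality, since $v_h(\Delta-\partial_t)v_h\ge0$. Any derivative $\xi\cdot\nabla u+\sigma\theta$ is admissible, since it is continuous, caloric in $\{u>0\}$, and zero elsewhere. By \eqref{eq:blowup}, for each $\eta$ these derivatives are $\eta$-thin at all small scales. We will often use the following remark: if $\lambda$ is a $\beta$-peak and $\|w\|_{\lambda/2}\ge2^{-\beta}\|w\|_\lambda$, then $\lambda/2$ is a $\beta$-peak too.

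\begin{lem}\label{lem:cpt}
Let $\beta>0$ and $\eta_i\to0$. Let $w_i$ be admissible and $\eta_i$-thin at a $\beta$-peak $\lambda_i$, and set $\tilde w_i=w_i(\lambda_i\circ\cdot)/\|w_i\|_{\lambda_i}$. Then the $\tilde w_i$ are locally uniformly bounded, and a subsequence converges locally uniformly in $(\R^n\setminus V)\times(-\infty,0]$ to a caloric polynomial $q$ of parabolic degree at most $\beta$. Moreover $\|\tilde w_i\|_s\to\|q\|_s$ for all $s>0$; in particular $\|q\|_1=1$.
\end{lem}
\begin{proof}
We have $\|\tilde w_i\|_R\le(2R)^\beta$ for $1\le R\le1/\lambda_i$. By interior estimates a subsequence converges, away from $V$, to a caloric function $q$ with the same growth. As $V$ has codimension two, $V\times\R$ is removable for bounded caloric functions. By Liouville's theorem $q$ is a polynomial of parabolic degree at most $\beta$.

Clearly $\liminf\|\tilde w_i\|_s\ge\|q\|_s$. Conversely, for $s'>s$ the functions $(|\tilde w_i|-\|q\|_{s'})_+$ are subcaloric and tend to $0$ in $L^2(C_{s'})$ by dominated convergence. By the local maximum principle they tend to $0$ uniformly in $C_s$. We conclude by letting $s'\downarrow s$.
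\end{proof}

\begin{lem}\label{lem:peak}
For every $\eps\in(0,\frac1{10}]$ there are a dyadic $\eta\le\frac12$ and $C>0$ such that, if $w$ is admissible and $\eta$-thin at a $(2-\eps)$-peak $\lambda$, then:
\begin{enumerate}[label=(\roman*)]
\item $\|w\|_{\lambda/2}\ge2^{-1-\eps}\|w\|_\lambda$;
\item $\|w\|_\lambda\le C\max_l|w(\lambda\circ Y_l)|$;
\item $\|w\|_\lambda\le3\big\|\int_0^1w(\cdot+sh)\,ds\big\|_\lambda$ for all $h=(\xi,\sigma)$ with $\sigma\le0$ and $|h|_p\le\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that one of the statements fails along a sequence $\eta_i\to0$, and apply Lemma~\ref{lem:cpt}. As $2-\eps<2$, the limit $q$ is an affine function of $x$ with $\|q\|_1=1$. Hence $\|q\|_{1/2}\ge\frac12$, which rules out the failure of (i). Also $\max_l|q(y_l)|\ge c$ for some $c>0$ depending only on the points $y_l$, which gives (ii) with $C=2/c$.

For (iii), we may assume that the rescaled vectors $\lambda_i^{-1}\circ h_i$ converge to some $(\xi,\sigma)$ with $|\xi|\le1$. If $x\notin V$, then $x+s\xi\notin V$ for all but at most one $s$. By dominated convergence the rescaled integrals converge at $(x,t)$ to $q(x+\xi/2)$. Since $\sup_{B_1}|q(\cdot+\xi/2)|\ge\|q\|_{1/2}\ge\frac12$, we reach a contradiction.
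\end{proof}

\begin{lem}\label{lem:dich}
Let $\eps,\eta$ be as in Lemma~\ref{lem:peak} and let $\lambda'\le\lambda_0\le\eta$ be dyadic. Let $w$ be admissible and $\eta$-thin at all dyadic scales in $[\lambda',\lambda_0]$. Then, for each dyadic $\lambda\in[\lambda',1]$, either
\[
\|w\|_\lambda\le\lambda_0^{-2}\|w\|_1\lambda^{2-\eps},
\]
or $\lambda'$ is a $(2-\eps)$-peak and $\|w\|_\lambda\le(\lambda/\lambda')^{1+\eps}\|w\|_{\lambda'}$.
\end{lem}
\begin{proof}
We may assume $\|w\|_\lambda>0$. Let $\lambda_*$ maximize $\mu^{\eps-2}\|w\|_\mu$ among dyadic $\mu\in[\lambda,1]$; it is a $(2-\eps)$-peak. If $\lambda_*>\lambda_0$, the first alternative holds. Otherwise, since $1+\eps<2-\eps$, Lemma~\ref{lem:peak}(i) shows inductively that all dyadic scales in $[\lambda',\lambda_*]$ are $(2-\eps)$-peaks and satisfy (i). This gives the second alternative.
\end{proof}

We also need to know that the temperature decays more slowly than any power. Bounds of this kind are obtained with barriers in \cite[\S8]{FRS}; we give a short proof. Fix a smooth $\varphi\ge0$ with integral $1$, supported in the interior of $C_1$, and set $\varphi_\lambda=\lambda^{-n-2}\varphi(\lambda^{-1}\circ\cdot)$.

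\begin{lem}\label{lem:theta}
For every $\eps\in(0,1)$ and all sufficiently small dyadic $\lambda$,
\[
\|\theta\|_\lambda\ge\int\theta\,\varphi_\lambda\ge\lambda^\eps .
\]
\end{lem}
\begin{proof}
Let $e$ be a unit vector orthogonal to $V$. For small $\lambda$, $\theta$ is positive and caloric in $B_{\lambda/2}(\frac34\lambda e)\times(-2\lambda^2,0)$. Harnack's inequality gives $\theta(\frac\lambda2e,-\frac{\lambda^2}4)\ge c\,\theta(\lambda e,-\lambda^2)$. Iterating, we find $\beta\ge1$ such that $\lambda^{-\beta}\|\theta\|_\lambda\to\infty$ as $\lambda\to0$. So $\theta$ has arbitrarily small $\beta$-peaks.

A caloric polynomial that is nonnegative for $t\le0$ is constant: otherwise its top homogeneous part would be nonnegative with zero Gaussian mean at $t=-1$. Thus, along $\beta$-peaks of $\theta$ tending to $0$, the limit in Lemma~\ref{lem:cpt} is $q\equiv1$. It follows that every small enough $\beta$-peak $\lambda$ satisfies
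\[
\|\theta\|_{\lambda/2}\ge2^{-\eps/2}\|\theta\|_\lambda,\qquad\int\theta\,\varphi_\lambda\ge\tfrac12\|\theta\|_\lambda .
\]
By induction all small dyadic scales are $\beta$-peaks. Hence $\int\theta\varphi_\lambda\ge c\lambda^{\eps/2}$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:translates}}
Let $\eta$ be given by Lemma~\ref{lem:peak} and set $\delta=c_p\eta^4/4$. By \eqref{eq:blowup} there is a dyadic $\lambda_0\le\eta$ such that $\|u-p\|_\lambda\le\delta\lambda^2$ for all $\lambda\le\lambda_0/\eta$. We take $c_0$ so small that $\rho\le\lambda_0$.

If $\lambda\in[\rho,\lambda_0]$ is dyadic, then $\|v_h\|_{\lambda/\eta}\le\delta\lambda^2/\eta^2$. So in $C_{\lambda/\eta}\cap\{\dist(x,V)>\eta\lambda\}$ both $u$ and $u(h+\cdot)$ are at least $c_p\eta^2\lambda^2-2\delta\lambda^2/\eta^2>0$. Hence $v_h$ is $\eta$-thin at all dyadic scales in $[\rho,\lambda_0]$. In the same way the first derivatives of $u$ are $\eta$-thin at all scales $\lambda\le\lambda_0$.

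\step{Step 1. Proof of (a) and (b).}
Statement (b) follows from Lemmas~\ref{lem:dich} and~\ref{lem:peak}(ii). If $\rho>0$, then $\|v_h\|_\rho\le\|v_h\|_{2\rho}\le4\delta\rho^2$, and (a) is Lemma~\ref{lem:dich} with $\lambda'=\rho$. If $\rho=0$, we use $\|v_h\|_{\lambda'}\le\delta\lambda'^2$ in that lemma and let $\lambda'\to0$.

\step{Step 2. Proof of (c).}
Suppose that (c) fails for $c_0=1/i$ at a point $h_i$, and let $\rho_i=\rho(h_i)$. Then $h_i\to0$ and $0<\rho_i\to0$. We apply Lemma~\ref{lem:dich} to $v_{h_i}$ with $\lambda=\lambda'=\rho_i$. The first alternative would give $\delta\rho_i^2\le C|h_i|\rho_i^{2-\eps}\le C\rho_i^{2+\eps}$, which is false for large $i$. So $\rho_i$ is a $(2-\eps)$-peak of $v_{h_i}$.

Let $u_i=\rho_i^{-2}u(h_i+\rho_i\circ\cdot)$. We have $u_i(0)\to0$, and $\nabla u_i(0)\to0$ by \eqref{eq:grad}. Also $|\nabla^2u_i|\le M$, and $\partial_tu_i\to0$ locally uniformly because $\theta$ is continuous and $\theta(0)=0$. So a subsequence converges locally uniformly to a time-independent solution $U$ of $\Delta U=\chi_{\{U>0\}}$, and $0\in\partial\{U>0\}$ by \eqref{eq:nondeg}. Since $\rho_i^{-2}v_{h_i}(\rho_i\circ\cdot)\to U-p$, we get
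\[
\|U-p\|_1\ge\delta,\qquad\|U-p\|_R\le4\delta R^{2-\eps}\quad\text{for }R=1,2,4,\dots
\]
Thus $U$ is not a homogeneous quadratic polynomial. By Lemma~\ref{lem:global} there are $\bar\mu\in(0,1)$ and $e$ with $\|U-\frac12(x\cdot e)_+^2\|_{\bar\mu}\le\frac14\delta_0\bar\mu^2$. Then the conclusion of (c) holds at $h_i$ with $\mu=\bar\mu\rho_i$ for large $i$, a contradiction. The last assertion in (c) follows from Lemma~\ref{lem:flat}.

\step{Step 3. Proof of (d).}
Let $\lambda$ be dyadic with $|h|_p\le\lambda<2|h|_p$; it is small if $c_0$ is. If $\rho>\lambda$, then (d) follows from $|\sigma|\le\lambda^2$. Assume $\rho\le\lambda$ and consider
\[
J=\xi\cdot\nabla u+\sigma\theta,\qquad\|J\|_1\le M\lambda,\qquad v_h=\int_0^1J(\cdot+sh)\,ds .
\]
By Lemma~\ref{lem:dich} with $\lambda'=\lambda$, either $\|J\|_\lambda\le C\lambda^{3-\eps}$, or $\lambda$ is a $(2-\eps)$-peak of $J$. In the second case $\|J\|_\lambda\le3\|v_h\|_\lambda$ by Lemma~\ref{lem:peak}(iii). Using (a), in both cases
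\[
\|J\|_\lambda\le C\lambda^{3-\eps}+C\rho^{1-\eps}\lambda^{1+\eps}.
\]
In $C_{\lambda^2}$ we have $u\le C\lambda^4$, so $|\xi\cdot\nabla u|\le C\lambda^3$ there by \eqref{eq:grad}. Lemma~\ref{lem:theta} at scale $\lambda^2$ now gives
\[
|\sigma|\lambda^{2\eps}\le|\sigma|\,\|\theta\|_{\lambda^2}\le\|J\|_\lambda+C\lambda^3,
\]
and (d) follows.\qed

\section{Polynomial approximation of the translates}\label{sec:poly}
We fix an integer $K\ge4$ and use Proposition~\ref{prop:translates} with
\[
\eps=\frac1{10K}.
\]
All sizes will be measured in powers of a small dyadic number $\omega$. The constants, and the required smallness of $\omega$, may depend on $u$, $K$ and the integer $m$ below, but on nothing else. Let $L=\log(1/\omega)$ and $\BB=\BB_{\omega^{40}}(0)$. For $r\in[\omega^K,\omega^3]$ and $\Lambda\le2L$ define
\begin{align*}
E(r)&=\{h\in\BB:\|v_h\|_\lambda\le\omega^{12}\lambda^2\text{ for all }\lambda\in[r,1]\},\\
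\cR(r,\Lambda)&=\{(x,t):-\omega^6\le t\le-r^2,\ |x|\le\Lambda|t|^{1/2}\},\\
\cW(r,\Lambda)=\ &\cR(r,\Lambda)\cap\{u\ge\omega^{10}|t|\}.
\end{align*}
Note that $0\in E(r)$. Taking $\lambda=2L|t|^{1/2}$ in the definition of $E(r)$ we see that, for small $\omega$,
\begin{equation}\label{eq:small}
|v_h|\le\omega^{11}|t|\quad\text{in }\cR(r,2L),\qquad\text{for all }h\in E(r).
\end{equation}
So $u$ and $u(h+\cdot)$ are both positive on $\cW(r,2L)$, and $v_h$ is caloric near this set. We prove the following.

\begin{prop}\label{prop:poly}
Let $m\ge8$ be an integer, let $\omega$ be small, and let $r\in[\omega^K,\omega^3]$. For every $X\in\cW(r,L)$ there is a polynomial $P$ on $\R^{n+1}$, of degree at most $m^m$, such that
\[
|v_h(X)-P(h)|\le C\omega^m\qquad\text{for all }h\in E(r).
\]
\end{prop}

We first show that on the level set $\{u=\omega^{10}|t|\}$ the translates satisfy an approximate nonlinear boundary condition.

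\begin{lem}\label{lem:line}
Let $X=(x,t)\in\cR(r,2L)$ with $u(X)=\omega^{10}|t|$, and let $\ell=\omega|t|^{1/2}$. There is a unit vector $e$ such that, for all $h\in E(r)$, the function
\[
f_h(s)=\ell^{-2}u\big(h+X+(\ell se,0)\big)
\]
is smooth and increasing on $[0,1]$, with
\begin{equation}\label{eq:fbounds}
0<f_h'(0)\le C\omega^4,\qquad\tfrac12\le f_h''\le2,\qquad|f_h^{(i)}|\le M_i\quad(i\ge2).
\end{equation}
Moreover, setting $z(h)=(f_h'(0),\dots,f_h^{(m+1)}(0))$, we have
\begin{equation}\label{eq:bc}
|f_h(0)-\Psi(z(h))|\le C\omega^m,\qquad\Psi(z)=z_1^2\,R(z_1,\dots,z_{m+1},1/z_2),
\end{equation}
where $R$ is a polynomial depending only on $m$.
\end{lem}
\begin{proof}
Let $\lambda=|X|_p$ and $\rho=\rho(X)$. We have $|t|^{1/2}\le\lambda\le3L|t|^{1/2}$, so $\omega^K\le\lambda\le3L\omega^3\le\omega$. By Proposition~\ref{prop:translates}(d),
\[
\frac{\lambda^2}{9L^2}\le|t|\le C\lambda^{3-3\eps}+C\rho^{1-\eps}\lambda^{1-\eps}.
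\]
For small $\omega$ the first term on the right is absorbed. Since $\lambda^{2\eps}\ge\omega^{1/5}$, we obtain $(\rho/\lambda)^{1-\eps}\ge cL^{-2}\omega^{1/5}\ge\omega^{1/4}$, and therefore
\[
\rho\ge\omega^{1/2}\lambda .
\]
In particular $\rho\ge|X|^{1/(2\eps)}$ and $0<u(X)\le\omega^9\rho^2$. So Proposition~\ref{prop:translates}(c) applies at $X$. It gives a vector $e$ and a scale $\mu\le\frac12$ with $\mu\ge c_0\omega^{1/2}\lambda\ge2\ell$.

Let $h\in E(r)$. On $X+C_\mu\subset C_{\mu+\lambda}$ we have $|v_h|\le\omega^{12}(\mu+\lambda)^2\le C\omega^{11}\mu^2\le\frac12\delta_0\mu^2$. Hence Lemma~\ref{lem:flat} applies to $\mu^{-2}u(h+X+\mu\circ\cdot)$, with the same vector $e$ for all $h$. By \eqref{eq:small}, $0<f_h(0)\le2\omega^8$. As $\ell/\mu\le\frac12$, we deduce that there is $s_h<0$ with $f_h(s_h)=f_h'(s_h)=0$, such that $f_h$ is smooth on $[s_h,1]$ and satisfies there the last two bounds in \eqref{eq:fbounds}. From $s_h^2/4\le f_h(0)$ we get $|s_h|\le C\omega^4$, and the first bound follows.

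To prove \eqref{eq:bc}, write $f=f_h$ and $z=z(h)$. The map $s\mapsto f'(s)$ is a diffeomorphism of $[s_h,0]$ onto $[0,z_1]$. So $f=\Phi(f')$ for a function $\Phi$ with $\Phi(0)=0$ and
\[
\Phi^{(i)}(f')=\Big(\frac1{f''}\frac d{ds}\Big)^if .
\]
For $i\ge1$ the right-hand side is a universal polynomial in $f',\dots,f^{(i+1)}$ and $1/f''$, hence it is bounded. Taylor's formula at $z_1$ gives
\[
0=\Phi(0)=f(0)+\sum_{i=1}^m\frac{(-z_1)^i}{i!}\Phi^{(i)}(z_1)+O(z_1^{m+1}).
\]
Since $\Phi'(z_1)=z_1/z_2$, every term of the sum contains the factor $z_1^2$. This is \eqref{eq:bc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
For a bounded function $g$ on $E(r)$ set
\[
[g]_D=\inf_{\deg P\le D}\ \sup_{E(r)}|g-P|.
\]
We will use the dual formula
\begin{equation}\label{eq:dual}
[g]_D=\sup\Big|\sum_ic_i\,g(h_i)\Big|.
\end{equation}
Here the supremum runs over finite families $h_i\in E(r)$, $c_i\in\R$ such that $\sum|c_i|\le1$ and $\sum c_iP(h_i)=0$ whenever $\deg P\le D$. On a finite set this is the Hahn--Banach theorem. The general case follows by compactness, because the restrictions to $E(r)$ of these polynomials form a finite-dimensional space.

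For $0\le j\le m$ let
\[
\Lambda_j=\Big(2-\frac jm\Big)L,\qquad a_j=\sup_{X\in\cW(r,\Lambda_j)}[h\mapsto v_h(X)]_{m^j}.
\]
We have $a_0\le1$ by \eqref{eq:small}. We will show that
\begin{equation}\label{eq:iter}
a_{j+1}\le C(\omega^3a_j+\omega^m)\qquad(0\le j<m).
\end{equation}
This implies $a_m\le C\omega^m$, which is the statement. In Steps 1 and 2 we estimate $[h\mapsto v_h(X)]_{m^{j+1}}$ on two parts of the boundary of $\cW(r,\Lambda_j-1)$, and in Step 3 we use the maximum principle.

\step{Step 1. The level set.}
Let $X\in\cW(r,\Lambda_j-1)$ with $u(X)=\omega^{10}|t|$, and use the notation of Lemma~\ref{lem:line}. For $s\in[0,1]$ the point $X_s=X+(\ell se,0)$ lies in $\cW(r,\Lambda_j)$, because $f_0$ is increasing and $\ell\le|t|^{1/2}$. Thus $g_h(s)=f_h(s)-f_0(s)=\ell^{-2}v_h(X_s)$ satisfies
\[
|g_h(s)|\le\omega^9,\qquad[h\mapsto g_h(s)]_{m^j}\le\ell^{-2}a_j .
\]
Let $\kappa=\omega^{1/(m+1)}$ and $m'=m(m+2)$. We use Lagrange interpolation at the nodes $0,\kappa,\dots,m'\kappa\in[0,1]$, together with \eqref{eq:fbounds}. For $1\le i\le m+1$ it gives
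\[
g_h^{(i)}(0)=\kappa^{-i}\sum_{l=0}^{m'}b_{il}\,g_h(l\kappa)+O(\kappa^{m'+1-i}),
\]
with coefficients $b_{il}$ depending only on $m$. Here $\kappa^{-i}\le\omega^{-1}$ and $\kappa^{m'+1-i}\le\omega^m$. Therefore $\zeta(h)=z(h)-z(0)$ satisfies $|\zeta|\le C\omega^8$, and there is a polynomial map $Q$ of degree at most $m^j$ with
\[
|\zeta-Q|\le C\min\{\omega^8,\ \omega^{-1}\ell^{-2}a_j+\omega^m\}\qquad\text{on }E(r).
\]
(If the first entry of the minimum is the smaller one, take $Q=0$.) In particular $|Q|\le C\omega^8$ on $E(r)$.

In the ball of radius $C\omega^8$ centered at $z(0)$ we have $z_2\ge\frac14$ and $|z_1|\le C\omega^4$. There the derivatives of $\Psi$ up to order $m+1$ are bounded. Because of the factor $z_1^2$, its first derivatives are $O(\omega^4)$. Let $\mathcal T$ be the Taylor polynomial of degree $m$ of $\Psi(z(0)+\cdot)-\Psi(z(0))$. By \eqref{eq:bc}, applied to $h$ and to $0$,
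\begin{align*}
g_h(0)&=\Psi(z(0)+\zeta(h))-\Psi(z(0))+O(\omega^m)\\
&=\mathcal T(Q(h))+O\big(\omega^4|\zeta(h)-Q(h)|+\omega^m\big).
\end{align*}
The polynomial $\mathcal T\circ Q$ has degree at most $m^{j+1}$. Multiplying by $\ell^2\le1$ we get
\[
[h\mapsto v_h(X)]_{m^{j+1}}\le C(\omega^3a_j+\omega^m).
\]

\step{Step 2. The initial time.}
Let $X\in\cW(r,2L)$ with $t=-\omega^6$. Then $u(X)\ge\omega^{16}$. As $u$ is Lipschitz, it is positive in $\BB_{2c\omega^{16}}(X)$ for some $c>0$, and $u+t$ is caloric there. By interior estimates, the space-time derivatives of $u$ of order $m+1$ are bounded by $C\omega^{-32(m+1)}$ in $\BB_{c\omega^{16}}(X)$. Since $|h|\le\omega^{40}$, Taylor's formula gives
\[
[h\mapsto v_h(X)]_m\le C\omega^{8(m+1)}\le C\omega^m .
\]

\step{Step 3. The maximum principle.}
Take $h_i,c_i$ as in \eqref{eq:dual} with $D=m^{j+1}$, and let $w=\sum c_iv_{h_i}$. This function is caloric near the compact set $\cW(r,\Lambda_j-1)$. At each point of the parabolic boundary of this set, one of the equalities
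\[
u=\omega^{10}|t|,\qquad t=-\omega^6,\qquad|x|=(\Lambda_j-1)|t|^{1/2}
\]
holds. In the first two cases $|w|\le C(\omega^3a_j+\omega^m)$ by Steps 1 and 2. In the third case $|w|\le1$ by \eqref{eq:small}. The function $|t|^{-n/2}e^{|x|^2/(4|t|)}$ is caloric for $t<0$, so
\[
|w|\le C(\omega^3a_j+\omega^m)+|t|^{-n/2}\exp\Big(\frac{|x|^2}{4|t|}-\frac{(\Lambda_j-1)^2}4\Big)\qquad\text{in }\cW(r,\Lambda_j-1).
\]
For small $\omega$ we have $(\Lambda_j-1)^2-\Lambda_{j+1}^2\ge L^2/m$. Hence in $\cW(r,\Lambda_{j+1})$ the last term is at most $\omega^{-nK}e^{-L^2/(4m)}\le\omega^m$. Taking the supremum over the families $h_i,c_i$ and using \eqref{eq:dual}, we obtain \eqref{eq:iter}.
\end{proof}

\section{Proof of Theorem~\ref{teo:lower}}\label{sec:lower}
Given $k$, we use the notation of Section~\ref{sec:poly} with $K=40k+2$ and $m=2K+21$. For small $\omega$ the error in Proposition~\ref{prop:poly} is then at most $\omega^{20}r^2$.

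\step{Step 1.} We claim that
\begin{equation}\label{eq:singclose}
\|v_h\|_\lambda\le\omega^{39}\lambda^2\qquad\text{for all }h\in\Sigma\cap\BB\text{ and all dyadic }\lambda\in[\omega^K,1].
\end{equation}
Indeed, $\rho(h)\le|h|^{5K}\le\omega^{200K}$ by Proposition~\ref{prop:translates}(c). Since $\lambda^{-\eps}\le\omega^{-1/10}$, part (a) gives
\[
\lambda^{-2}\|v_h\|_\lambda\le C\omega^{40-1/10}+C(\rho(h)/\lambda)^{1-\eps}\le\omega^{39}.
\]

\step{Step 2.} Let $r_j=\omega^j$. We construct sets $Z_3\supset Z_4\supset\dots\supset Z_K$, of complexity bounded in terms of $n$ and $K$ only, such that
\begin{equation}\label{eq:trap}
\Sigma\cap\BB\subset Z_j\subset E(r_j).
\end{equation}
We can take $Z_3=\BB$, because $\|v_h\|_1\le M\omega^{40}\le\omega^{12}r_3^2$ for $h\in\BB$.

Assume that $Z_j$ is given, with $j<K$. By \eqref{eq:blowup}, $u(r_j\circ Y_l)\ge cr_j^2$, so the points $r_j\circ Y_l$ belong to $\cW(r_j,L)$. Proposition~\ref{prop:poly} provides polynomials $P_0,\dots,P_n$ of degree at most $m^m$ with
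\[
|v_h(r_j\circ Y_l)-P_l(h)|\le\omega^{20}r_j^2\qquad\text{for all }h\in E(r_j).
\]
We set
\[
Z_{j+1}=\{h\in Z_j:|P_l(h)|\le2\omega^{20}r_j^2\text{ for }l=0,\dots,n\}.
\]
By \eqref{eq:singclose}, this set contains $\Sigma\cap\BB$.

Now let $h\in Z_{j+1}$. Then $|v_h(r_j\circ Y_l)|\le3\omega^{20}r_j^2$ for all $l$. Also $\rho(h)<r_j$, because $h\in E(r_j)$ and $\omega^{12}\le\delta$. Proposition~\ref{prop:translates}(b) with $\lambda'=r_j$ yields
\[
\|v_h\|_\lambda\le C\big(\omega^{39}+\omega^{20}(r_j/\lambda)^{1-\eps}\big)\lambda^2\le C\omega^{20}\lambda^2
\]
for all dyadic $\lambda\in[r_j,1]$. As $\|v_h\|_\lambda$ is nondecreasing in $\lambda$, we get $\|v_h\|_\lambda\le C\omega^{18}\lambda^2\le\omega^{12}\lambda^2$ for all $\lambda\in[r_{j+1},1]$. So $h\in E(r_{j+1})$, and \eqref{eq:trap} holds for $j+1$.

\step{Step 3.} Let $r=\omega^K$ and consider the smooth function $F(h)=\int v_h\,\varphi_r$. If $h\in E(r)$, then $\|v_h\|_r\le\omega^{12}r^2$ and $\|u(h+\cdot)\|_r\le Cr^2$. Hence
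\[
|F(h)|\le r^2,\qquad|\nabla F(h)|=\Big|\int u(h+\cdot)\nabla\varphi_r\Big|\le Cr .
\]
Moreover, by Lemma~\ref{lem:theta} and $r^\eps=\omega^{1/10}$,
\[
\partial_tF(h)=\int\theta\,\varphi_r-\int v_h\,\partial_t\varphi_r\ge\omega^{1/10}-C\omega^{12}\ge\omega .
\]
We apply Lemma~\ref{lem:sard} to $F$ on $Z_K\subset E(r)$. It shows that $\pi_t(\Sigma\cap\BB)$ is covered by $N(n,k)$ intervals of length $C\omega^{K-1}=C\omega\,(\omega^{40})^k$.

Finally, given a small $d$, choose a dyadic $\omega$ with $\omega^{40}$ comparable to $d$, such that $\BB$ contains the image of $\BB_d(X_0)$ under the initial translation and rescaling. In the original variables the intervals have length at most $C\omega d^k\le d^k$.\qed

\section{Proof of Theorem~\ref{teo:main}}\label{sec:main}
On the maximal stratum we use Colombo's pointwise smooth expansion, stated in \cite[\S1.1]{Col} and proved in \cite[\S5]{Col}. It extends to all of $\Sigma_{n-1}$ the expansion of \cite[\S13]{FRS}.

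\begin{teo}[\cite{Col}]\label{teo:col}
Let $0\in\Sigma_{n-1}$, with blow-up $\frac12(x\cdot\nu)^2$, and let $j\ge4$. There are polynomials $\cA^+,\cA^-$, each equal to $x\cdot\nu$ plus terms of parabolic degree at least two, and constants $C,\beta,\bar r>0$, such that for all $r<\bar r$
\begin{equation}\label{eq:col}
r^{-n-2}\int_{B_r\times[-r^2,-r^{2+\beta}]}\Big|u-\tfrac12(\cA^+)_+^2-\tfrac12(\cA^-)_-^2\Big|^2\le Cr^{2j}.
\end{equation}
Moreover $\partial_t\cA^+(0)>\partial_t\cA^-(0)$.
\end{teo}

The last inequality is also used in \cite[\S5]{Col}; we recall why it holds. By the main theorem of \cite[\S4]{Col}, the functions $r^{-3}(u-\frac12(x\cdot\nu)^2)(r\circ\cdot)$ converge uniformly in $C_1$. By \eqref{eq:col} the limit is $(x\cdot\nu)_+Q^+-(x\cdot\nu)_-Q^-$, where $Q^\pm$ is the part of $\cA^\pm$ of parabolic degree two. So the average of $\partial_tu$ over $C_r$ equals $c_n(\partial_t\cA^+(0)-\partial_t\cA^-(0))\,r+o(r)$, with $c_n>0$. This average is at least $cr$ by \cite[Lemma 8.4]{FRS}; see also \cite[\S4]{Col}.

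The next statement can also be deduced from Sard's theorem and the smooth fronts constructed in \cite[\S5]{Col}. We derive it directly from the expansion.

\begin{prop}\label{prop:top}
Let $k\ge1$. Then $\Sigma_{n-1}$ is a countable union of bounded sets $S$ with the following property: there are $N,d_0>0$ such that, for all $X_0\in S$ and $d<d_0$, the set $\pi_t(S\cap\BB_d(X_0))$ is covered by $N$ intervals of length $d^k$.
\end{prop}
\begin{proof}
We apply Theorem~\ref{teo:col} with $j=2k+3$ at every point of $\Sigma_{n-1}$. Split $\Sigma_{n-1}$ into countably many bounded sets $S$, on each of which the vectors $\nu$ differ by at most $\frac1{100}$ and the following quantities are bounded: the degrees and coefficients of $\cA^\pm$, the constants $C$, $1/\beta$, $1/\bar r$, and $1/(\partial_t\cA^+(0)-\partial_t\cA^-(0))$.

Let $X_0,X_1\in S$ with $|X_1-X_0|\le d$, and set $r=100\sqrt d$. Denote by $\nu_i$ and $\cA_i^\pm$ the vector and the polynomials at $X_i=(x_i,t_i)$, the latter written in the original variables. For small $d$, the cylinders
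\[
\mathcal Q^\pm=B_{r/8}\big(x_0\pm\tfrac r2\nu_0\big)\times\big(t_0-\tfrac{r^2}2,\ t_0-\tfrac{r^2}4\big)
\]
lie in the domain of integration of \eqref{eq:col} for both points. All four polynomials are at least $r/4$ on $\mathcal Q^+$ and at most $-r/4$ on $\mathcal Q^-$. So on $\mathcal Q^\pm$ the two expansions reduce to $\frac12(\cA_0^\pm)^2$ and $\frac12(\cA_1^\pm)^2$. Subtracting them, we find
\[
r^{-n-2}\int_{\mathcal Q^\pm}|\cA_0^\pm-\cA_1^\pm|^2\le Cr^{2j-2}.
\]
After rescaling, the equivalence of norms on polynomials of bounded degree gives
\[
|\cA_0^\pm-\cA_1^\pm|(X_1)+r\,|\nabla(\cA_0^\pm-\cA_1^\pm)|(X_1)\le Cr^{j-1}.
\]
The polynomial $\cA_1^+-\cA_1^-$ and its spatial gradient vanish at $X_1$. Hence $F=\cA_0^+-\cA_0^-$ satisfies $|F|+|\nabla F|\le Cr^{j-2}\le C'd^{k+1/2}$ at $X_1$. We have shown that $S\cap\BB_d(X_0)$ is contained in
\[
Z=\{X\in\BB_d(X_0):F^2+|\nabla F|^2\le(C'd^{k+1/2})^2\}.
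\]
This set has bounded complexity, and $\partial_tF\ge c>0$ on it for small $d$. The claim follows from Lemma~\ref{lem:sard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
Fix $k\ge1$. By Theorem~\ref{teo:lower}, the set $\Sigma\setminus\Sigma_{n-1}$ (which is empty if $n=1$) is also a countable union of bounded sets with the property in Proposition~\ref{prop:top}. It suffices to group its points according to how small $d$ has to be.

Let $S$ be any of these sets, in either part of $\Sigma$. For small $d$ we can cover $S$ with $Cd^{-n-1}$ balls $\BB_d(X_0)$ centered at points of $S$. Thus $\pi_t(S)$ is covered by $CNd^{-n-1}$ intervals of length $d^k$, and its upper box dimension is at most $(n+1)/k$.

So $\cS$ is a countable union of sets of upper box dimension at most $(n+1)/k$. Its packing dimension, and hence its Hausdorff dimension, is therefore at most $(n+1)/k$. Since $k$ is arbitrary, both are zero. Finally, if $t\notin\cS$, all free boundary points at time $t$ are regular, and the free boundary at that time is a $C^\infty$ hypersurface.
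\end{proof}

\end{document}
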